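\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Oc}{\mathcal O}
\newcommand{\pf}{\mathfrak p}
\newcommand{\qf}{\mathfrak q}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Nm}{\operatorname{N}}

\title[Octahedral forms ramified at a single prime]{Octahedral Forms of Weight One Ramified at a Single Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F80; Secondary 11R16, 11R32, 11F33}
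\keywords{Modular forms of weight one, octahedral representations, quartic fields, restricted ramification, theta series}

\begin{document}
\begin{abstract}
We prove that for infinitely many primes $p$ there is an $S_4$-extension of $\Q$ in which $p$ is the only ramified prime, and an octahedral newform of weight one and level $p$ or $p^2$. Thus there are infinitely many non-dihedral newforms of weight one and prime-power level, even up to twisting. The proof combines a dimension count in a totally real cubic field with a parity argument for the coefficients of a quaternary theta series. We also deduce that at least one of the following sets is infinite: the octahedral newforms of prime level, and the quartic fields of prime discriminant.
\end{abstract}
\maketitle

\section{Introduction}

Put $G_\Q=\Gal(\overline\Q/\Q)$. Deligne and Serre \cite{DS} attach to every cuspidal newform of weight one and level $N$ an irreducible representation
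\[
  \rho:G_\Q\longrightarrow\GL_2(\C)
\]
of conductor $N$. This representation is odd, that is, complex conjugation has determinant $-1$. Its image in $\PGL_2(\C)$ is dihedral or isomorphic to one of $A_4$, $S_4$, $A_5$. The form is called exotic in the last three cases, and octahedral in the case of $S_4$.

Dihedral forms of prime level are supplied in abundance by the class groups of the fields $\Q(\sqrt{-p})$. Exotic forms are much rarer. They lead to the following question.

\begin{problem}
Are there infinitely many primes $p$ for which there is an exotic newform of weight one whose level is a power of $p$?
\end{problem}

Serre \cite{Serre77} classified the exotic forms of prime level in terms of number fields. In particular, for $p\equiv5\pmod8$ they are octahedral and come from non-real quartic fields of discriminant $p^3$. Duke \cite{Duke} and Michel and Venkatesh \cite{MV} bounded the number of exotic forms from above, and Bhargava and Ghate \cite{BG} showed that the number of octahedral forms of prime level is bounded on average.

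An affirmative answer to the problem requires infinitely many extensions of $\Q$ with group $A_4$, $S_4$ or $A_5$, each ramified at a single prime. Their existence is predicted by a conjecture of Jones and Roberts \cite{JR}, but to our knowledge no proof has been published for any of the three groups. Sieve methods give fields with a bounded number of ramified primes. For instance, Taniguchi and Thorne \cite{TT} obtain many quartic fields whose discriminant is squarefree and has at most eight prime factors. We answer the question using the group $S_4$. By an $S_4$-quartic field we mean a quartic field whose normal closure has this Galois group.

\begin{theorem}\label{thm:main}
There are infinitely many primes $p\equiv5\pmod 8$ for which at least one of the following statements holds.
\begin{enumerate}
\item[(a)] There exist a totally complex $S_4$-quartic field of discriminant $p^3$ and an octahedral newform of weight one and level $p$.
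\item[(b)] There exist a totally complex $S_4$-quartic field of discriminant $p$ and an octahedral newform of weight one and level $p^2$.
\end{enumerate}
For each of these primes there is an octahedral newform of weight one and level exactly $p^2$ whose nebentypus has conductor $p$ and order $4$.
\end{theorem}

In particular, infinitely many $S_4$-extensions of $\Q$ are ramified at only one finite prime. The conjecture of Jones and Roberts predicts a positive density of such primes, which we do not obtain. Nor does the argument decide which of (a) and (b) occurs infinitely often.

The fields are built on cubic fields defined by polynomials $X^3-2\ell X+t$, where $\ell$ is a prime and
\begin{equation}\label{eq:basic}
  32\ell^3-27t^2=py^2.
\end{equation}
The factor $y^2$ contributes no ramification, so we do not need prime values of a polynomial. For suitable $\ell$ we show that \eqref{eq:basic} is soluble with $p$ prime by proving that a certain sum over $t$ is odd.

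Several ingredients have a long history. Detecting a prime times a square by the parity of a number of representations is the method of Bouniakowsky and Liouville; see \cite{Dickson}. That the coefficients of a modular form of integral weight are governed, modulo a fixed integer, by Frobenius classes was exploited by Serre \cite{Serre76}. Ono and Skinner \cite{OS} applied this in half-integral weight, multiplying by a theta series congruent to $1$ modulo $2$ and passing from one nonzero coefficient to infinitely many. Cubic trinomials were used by Honda \cite{Honda} to construct unramified cubic extensions of real quadratic fields. The description of quartic fields by elements of square norm in the cubic resolvent is classical \cite{Heilbronn}, and our count of such elements modulo $4$ is of the kind made by Armitage and Fr\"ohlich \cite{AF}.

Section~2 reduces the theorem to the existence of suitable cubic fields. Section~3 contains the parity argument. The cubic fields are constructed in Section~4, where Theorem~\ref{thm:main} is proved. Section~5 discusses what is left open at prime level.

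\section{From cubic fields to octahedral forms}

We use two known results. The first is Tate's lifting theorem \cite[\S6]{Serre77}. Let $\tilde\rho:G_\Q\to\PGL_2(\C)$ be continuous. For every prime $q$, let $\rho_q$ be a lift to $\GL_2(\C)$ of the restriction of $\tilde\rho$ to a decomposition group at $q$, and suppose that almost all $\rho_q$ are unramified. Then $\tilde\rho$ has a lift $\rho:G_\Q\to\GL_2(\C)$ which agrees with $\rho_q$ on the inertia group at $q$ for every $q$.

The second is the theorem of Langlands and Tunnell \cite{Langlands,Tunnell}. Every odd irreducible continuous representation $\rho:G_\Q\to\GL_2(\C)$ with solvable image is attached to a newform of weight one, whose level is the conductor of $\rho$ and whose nebentypus is $\det\rho$.

\begin{proposition}\label{prop:lift}
Let $p\equiv5\pmod8$ be a prime which is the discriminant of a cubic field $K$. Then $p$ satisfies all the conclusions of Theorem~\ref{thm:main}.
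\end{proposition}

\begin{proof}
The field $K$ is totally real, and its normal closure $L=K(\sqrt p)$ has Galois group $S_3$. The prime $2$ is unramified in $K$, and $p\Oc_K=\pf^2\qf$ with $\pf\ne\qf$. Put $S=\{\pf,\qf\}$. We first find $\delta\in K^\times$ with the following properties:
\begin{enumerate}
\item[(i)] $K(\sqrt\delta)/K$ is unramified at every finite prime outside $S$;
\item[(ii)] $\Nm_{K/\Q}\delta$ is a square in $\Q$;
\item[(iii)] $\delta$ is not totally positive, or it is a non-square in at least one of the completions $K_\pf$, $K_\qf$.
\end{enumerate}

All dimensions below are over $\F_2$. Let $C$ be the quotient of the class group of $K$ by the classes of $\pf$ and $\qf$, and put $h=\dim C/2C$. Let $B\subset K^\times/K^{\times2}$ consist of the classes with even valuation at every finite prime outside $S$. There is an exact sequence
\[
  1\longrightarrow\Oc_{K,S}^\times/\Oc_{K,S}^{\times2}\longrightarrow B
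  \longrightarrow C[2]\longrightarrow1.
\]
The group of $S$-units has rank $4$ and torsion subgroup $\{\pm1\}$. Therefore $\dim B=5+h$.

Every class in $B$ has a representative which is a unit at the primes above $2$, and this representative is unique up to the square of such a unit. Reduction modulo $4$ thus defines a homomorphism from $B$ to the group of square classes of $(\Oc_K/4\Oc_K)^\times$. Since $2$ is unramified, $(\Oc_K/4\Oc_K)^\times$ is the product of a group of odd order and the additive group $\Oc_K/2\Oc_K$. It has $8$ square classes, so the kernel $U$ of our homomorphism has dimension at least $2+h$.

Every $\delta\in U$ satisfies (i). Its norm has even valuation at all primes other than $p$. For a representative which is a unit above $2$, the norm is also congruent to $1$ modulo $4$. As $p\equiv1\pmod4$, the norm is a square or $p$ times a square. Hence the classes in $U$ satisfying (ii) form a subgroup of dimension at least $1+h$.

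If $\delta\in U$ fails (iii), then $K(\sqrt\delta)/K$ is unramified at all places, including the real ones, and the primes of $S$ split completely in it. By class field theory, these classes form a group of dimension at most $h$. An element satisfying (i)--(iii) therefore exists. We fix one; by (iii), it is not a square in $K$.

Let $\delta_1,\delta_2,\delta_3$ be its conjugates and put $M=L(\sqrt{\delta_1},\sqrt{\delta_2},\sqrt{\delta_3})$. By (i), the Galois extension $M/\Q$ is unramified at every prime other than $p$. By (ii), the product of the three square roots is rational. Thus $\Gal(M/\Q)$ acts on them by signed permutations with an even number of sign changes, and it embeds in $V\rtimes S_3\cong S_4$, where $V\cong(\Z/2\Z)^2$. It surjects onto $S_3$, so its intersection with $V$ is either trivial or all of $V$. In the first case $\delta$ would be a square in $K(\sqrt p)$, and so $p\delta$ would be a square in $K$. This contradicts (ii). We conclude that $\Gal(M/\Q)\cong S_4$, and we obtain an octahedral projective representation $\tilde\rho$.

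Let $I\subset D\subset S_4$ be the inertia and decomposition groups of a prime of $M$ above $p$. Their images in $S_3$ coincide and have order $2$. Hence the ramification is tame, and $I$ is generated by a transposition or a $4$-cycle. Frobenius acts on $I$ by raising to the power $p$, and this action is trivial because $p\equiv1\pmod4$. Thus $D$ centralizes $I$, which leaves three cases. In each of them we apply Tate's theorem, taking unramified local lifts at all primes other than $p$.

\emph{Case 1: $D=I$ has order $2$.} At $p$ take the lift $\psi\oplus1$, where $\psi$ is the nontrivial character of $D$. The determinant of the resulting global lift is the quadratic character modulo $p$, which is even. Complex conjugation then acts by a scalar, so $M$ is totally real and $\delta$ is totally positive. Moreover, the completions of $M$ above $p$ have degree $2$ over $\Q_p$, as does $K_\pf$. Hence $\delta$ is a square in $K_\pf$, and by (ii) it is also a square in $K_\qf=\Q_p$. This contradicts (iii), so Case~1 does not occur.

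\emph{Case 2: $D=I$ is cyclic of order $4$.} At $p$ the representation $\tilde\rho$ has a lift $\psi\oplus1$, where $\psi$ is a faithful character of $D$. The global lift $\rho$ has conductor $p$, and $\det\rho$ is a character modulo $p$ of order $4$.

\emph{Case 3: $I$ has order $2$ and $D\cong(\Z/2\Z)^2$.} The tame Galois group of $\Q_p$ is topologically generated by a Frobenius element $\sigma$ and a generator $\tau$ of tame inertia, subject to the relation $\sigma\tau\sigma^{-1}=\tau^p$. Let $\zeta$ be a primitive eighth root of unity, so that $\zeta^p=-\zeta$. The assignment
\[
  \tau\longmapsto\begin{pmatrix}\zeta&0\\0&-\zeta\end{pmatrix},\qquad
  \sigma\longmapsto\begin{pmatrix}0&1\\1&0\end{pmatrix}
\]
respects this relation. All ordered pairs of distinct commuting involutions in $\PGL_2(\C)$ are conjugate, so after a change of basis it defines a local lift of $\tilde\rho$. This lift is tame, inertia fixes no nonzero vector, and the image of $\tau$ has determinant $-\zeta^2$. The global lift $\rho$ therefore has conductor $p^2$, and $\det\rho$ is again a character modulo $p$ of order $4$.

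Since $p\equiv5\pmod8$, a character modulo $p$ of order $4$ is odd. In Cases~2 and~3 the representation $\rho$ is consequently odd, and it is attached to an octahedral newform of level $p$ or $p^2$, respectively. Complex conjugation is nontrivial in $S_4$ and trivial in $S_3$, so it is a double transposition. The quartic subfields of $M$ are thus totally complex. Their discriminant is $p^{4-j}$, where $j$ is the number of orbits of $I$ on four letters. This gives (a) in Case~2 and (b) in Case~3.

In Case~2, twist $\rho$ by the quadratic character modulo $p$. The projective image and the determinant do not change, and both characters of inertia become nontrivial. The twist has conductor $p^2$, which proves the last assertion.
\end{proof}

\section{A parity argument}

For an integer $m$ put
\[
  r(m)=\#\{(u,v)\in\Z^2:u\equiv v\equiv1\ (\mathrm{mod}\ 4),\ u^2+4v^2=m\}.
\]
In particular, $r(m)=0$ for $m\le0$.

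\begin{lemma}\label{lem:r}
Let $m\equiv5\pmod8$ be positive. If $r(m)$ is odd, then $m=py^2$ for an integer $y$ and a prime $p\equiv5\pmod8$. If $m$ is prime, then $r(m)=1$. For every prime $\ell\nmid2m$ we have $r(\ell^2m)\equiv r(m)\pmod2$.
\end{lemma}

\begin{proof}
In a representation of $m$ as a sum of two squares, one of the two integers is odd and the other is twice an odd number. Allowing for order and signs, there are $8r(m)$ such representations. By Jacobi's formula,
\begin{equation}\label{eq:jacobi}
  2r(m)=\sum_{d\mid m}\chi_{-4}(d).
\end{equation}
The right-hand side is multiplicative. Its value at $q^e$ is $e+1$ if $q\equiv1\pmod4$, and it is $1$ or $0$, according as $e$ is even or odd, if $q\equiv3\pmod4$. In both cases this value is even exactly when $e$ is odd. If $r(m)$ is odd, it follows that exactly one prime divides $m$ to an odd power. Then $m=py^2$ with $y$ odd, and $p\equiv m\pmod8$. The other two assertions follow from \eqref{eq:jacobi}, since its right-hand side takes the value $1$ or $3$ at $\ell^2$.
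\end{proof}

The next lemma is a form of the argument in \cite{Serre76}.

\begin{lemma}\label{lem:frob}
Let $N$ have no prime factor other than $2$ and $3$. Let $F$ be a holomorphic modular form of weight $2$ on $\Gamma_1(N)$ with Fourier coefficients $a(n)\in\Z$. There is a finite Galois extension $\Omega/\Q$, unramified at all primes greater than $3$, such that
\[
  a(32\ell_1^k)\equiv a(32\ell_2^k)\pmod2,\qquad k\ge0,
\]
whenever the primes $\ell_1,\ell_2>3$ have the same Frobenius class in $\Gal(\Omega/\Q)$.
\end{lemma}

\begin{proof}
The form $F$ is a finite linear combination of series $g(dz)$ with $d\mid N$. Here $g$ is either a normalized cuspidal newform of level dividing $N$, or an Eisenstein series with coefficients
\[
  b_g(n)=\sum_{c\mid n}\chi_1(n/c)\chi_2(c)\,c,\qquad n\ge1,
\]
where $\chi_1,\chi_2$ are primitive characters, possibly trivial, of conductors dividing $N$; see \cite[Chapters~4 and~5]{DiSh}. In both cases the coefficients $b_g(n)$, $n\geq1$, are algebraic integers and are multiplicative in $n$. Since the $a(n)$ are rational, the linear combination may be taken with algebraic coefficients. By multiplicativity, there are algebraic numbers $\gamma_g$ such that
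\begin{equation}\label{eq:decomp}
  a(32m)=\sum_g\gamma_g\,b_g(m)\qquad\text{whenever }(m,6)=1.
\end{equation}

Let $E$ be a number field containing all the coefficients and character values involved, and let $\lambda$ be a prime of $E$ above $2$. Choose $e\geq1$ such that $e+v_\lambda(\gamma_g)\ge1$ for every $g$. To each $g$ there is attached a continuous representation $G_\Q\to\GL_2(\Oc_{E,\lambda})$, unramified at all primes $\ell>3$, in which a Frobenius element at $\ell$ has trace $b_g(\ell)$ and determinant $\chi_g(\ell)\ell$, where $\chi_g$ is the nebentypus \cite[Chapter~9]{DiSh}. For an Eisenstein series it is a sum of two characters. Let $\Omega$ be the compositum of the fields cut out by these representations modulo $\lambda^e$.

The Hecke recursion expresses $b_g(\ell^k)$ as a polynomial in $b_g(\ell)$ and $\chi_g(\ell)\ell$ whose coefficients are integers independent of $\ell$. If $\ell_1$ and $\ell_2$ have the same Frobenius class in $\Gal(\Omega/\Q)$, then $b_g(\ell_1^k)\equiv b_g(\ell_2^k)\pmod{\lambda^e}$ for every $g$. By \eqref{eq:decomp}, the integer $a(32\ell_1^k)-a(32\ell_2^k)$ is divisible by $\lambda$, and hence by $2$.
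\end{proof}

For a prime $\ell\equiv5\pmod{24}$ define the finite sum
\begin{equation}\label{eq:R}
  R(\ell)=\sum_{\substack{t\in\Z,\ \ell\nmid t\\ t\equiv11\ (\mathrm{mod}\ 24)}}
  r(32\ell^3-27t^2).
\end{equation}
Every argument of $r$ in this sum is congruent to $5$ modulo $8$.

\begin{lemma}\label{lem:odd}
There is a finite Galois extension $\Omega/\Q$, containing the $24$th roots of unity and unramified at all primes greater than $3$, with the following property. If a prime $\ell>3$ has the same Frobenius class as $5$ in $\Gal(\Omega/\Q)$, then $R(\ell)$ is odd.
\end{lemma}

\begin{proof}
For $j\in\{7,11\}$ consider the theta series
\[
  F_j(z)=\sum_{\substack{t,u,v,w\in\Z\\ t\equiv j\ (\mathrm{mod}\ 24)\\
  u\equiv v\equiv1\ (\mathrm{mod}\ 4)}}e^{2\pi i(27t^2+u^2+4v^2+w^2)z}
  =\sum_{n\ge0}a_j(n)e^{2\pi inz}.
\]
A series $\sum_{t\equiv b\ (\mathrm{mod}\ c)}e^{2\pi it^2z}$ is a holomorphic modular form of weight $1/2$ on $\Gamma_1(4c^2)$; see \cite{SS}. The function $F_j$ is a product of four such series, evaluated at $27z$, $z$, $4z$ and $z$. It is therefore a holomorphic modular form of weight $2$ on $\Gamma_1(2^83^5)$. The terms with $w\ne0$ occur in pairs, so
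\begin{equation}\label{eq:aj}
  a_j(n)\equiv\sum_{t\equiv j\ (\mathrm{mod}\ 24)}r(n-27t^2)\pmod2.
\end{equation}

Let $\ell\equiv5\pmod{24}$ be prime, and take $j=11$ and $n=32\ell^3$ in \eqref{eq:aj}. The terms with $\ell\nmid t$ sum to $R(\ell)$. The other terms have $t=\ell s$ with $s\equiv7\pmod{24}$, and they equal $r(\ell^2(32\ell-27s^2))$. If $32\ell-27s^2$ is positive, then $0<|s|<\ell$, so this number is not divisible by $\ell$. Lemma~\ref{lem:r} allows us to remove the factor $\ell^2$ without changing the parity. We obtain
\begin{equation}\label{eq:Rmod2}
  R(\ell)\equiv a_{11}(32\ell^3)+a_7(32\ell)\pmod2.
\end{equation}

Let $\Omega$ be generated by the $24$th roots of unity and the two fields given by Lemma~\ref{lem:frob} for $F_7$ and $F_{11}$. If $\ell$ has the same Frobenius class as $5$, then $\ell\equiv5\pmod{24}$, and \eqref{eq:Rmod2} gives $R(\ell)\equiv R(5)\pmod2$. The only integer $t\equiv11\pmod{24}$ with $27t^2<4000$ is $t=11$. As $4000-27\cdot11^2=733$ is prime, $R(5)=r(733)=1$.
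\end{proof}

\section{Construction of the cubic fields}

\begin{proposition}\label{prop:cubic}
Let $\Sigma$ be a finite set of primes greater than $3$. There is a cubic field whose discriminant is a prime $p\equiv5\pmod8$ not belonging to $\Sigma$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the field of Lemma~\ref{lem:odd}. It is linearly disjoint from the cyclotomic field of conductor $\prod_{q\in\Sigma}q$, because no prime ramifies in both fields. By Chebotarev's theorem there is a prime $\ell>3$ which has the same Frobenius class as $5$ in $\Gal(\Omega/\Q)$ and satisfies
\begin{equation}\label{eq:nonres}
  \left(\frac{6\ell}{q}\right)=-1\qquad\text{for all }q\in\Sigma.
\end{equation}
Since $R(\ell)$ is odd, some term of \eqref{eq:R} is odd. Lemma~\ref{lem:r} gives integers $t,y$ and a prime $p\equiv5\pmod8$ such that
\[
  \Delta:=32\ell^3-27t^2=py^2,\qquad t\equiv11\pmod{24},\qquad \ell\nmid t.
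\]
In particular, $\Delta$ is coprime to $6\ell$. Multiplying by $3$, we find that $6\ell(4\ell)^2\equiv(9t)^2\pmod p$. In view of \eqref{eq:nonres}, the prime $p$ is not in $\Sigma$.

The polynomial $f(X)=X^3-2\ell X+t$ has discriminant $\Delta$. Its reduction modulo $3$ is $X^3-X+2$, which has no root in $\F_3$. Hence $f$ defines a cubic field $K$, and the quotient of $\Delta$ by the discriminant $d_K$ is the square of an integer.

Let $q$ be a prime dividing $\Delta$. If $f$ had a triple root modulo $q$, this root would be zero, since $q\ne3$ and the coefficient of $X^2$ vanishes. Then $q$ would divide $2\ell$, which is false. So $f$ has a double root and a simple root in $\F_q$, and the simple root lifts to $\Q_q$ by Hensel's lemma. Thus $K\otimes\Q_q$ is the product of $\Q_q$ and a quadratic \'etale algebra. As $q$ is odd, it follows that $q^2\nmid d_K$. The discriminant $d_K$ is therefore the squarefree part of $\Delta$, which is $p$.
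\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\Sigma$ in Proposition~\ref{prop:cubic} is arbitrary, so infinitely many primes satisfy the hypothesis of Proposition~\ref{prop:lift}. Each of them has the required properties.
\end{proof}

\section{The case of prime level}

One of the alternatives in Theorem~\ref{thm:main} must hold infinitely often. Consequently, at least one of the two parts of the following conjecture is true.

\begin{conjecture}
There are infinitely many octahedral newforms of weight one and prime level, and there are infinitely many quartic fields of prime discriminant.
\end{conjecture}

Both parts follow from Bouniakowsky's conjecture on prime values of polynomials, applied to $256m^3-27$. We record the deduction, which extends the classical example $p=229$ of \cite{Serre77}.

\begin{proposition}\label{prop:cond}
Let $m\ge1$, and suppose that $p=256m^3-27$ is prime. Then there are an octahedral newform of weight one and level $p$ and a quartic field of discriminant $p$.
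\end{proposition}

\begin{proof}
The polynomial $f=X^3-4mX+1$ has no rational root and has discriminant $p\equiv5\pmod8$. Let $\alpha$ be a root and put $K=\Q(\alpha)$. Then $\Oc_K=\Z[\alpha]$, and $f'(\alpha)$ has norm $-p$ and generates the different $\pf$. The element
\[
  \delta=-pf'(\alpha)=p(4m-3\alpha^2)
\]
has norm $p^4$ and is congruent modulo $4$ to the square of the unit $\alpha$. Its valuation at $\pf$ is $3$. It therefore satisfies (i)--(iii) in the proof of Proposition~\ref{prop:lift}, and the inertia group at $p$ has order $4$. We are in Case~2 of that proof, which gives a form of level $p$.

The polynomial $X^4+X+m$ has no real root, and its cubic resolvent $X^3-4mX-1$ is irreducible. Hence it is irreducible. Its discriminant is the prime $p$, and so is the discriminant of the field it defines.
\end{proof}

For a general solution of \eqref{eq:basic}, the element $f'(\alpha)$ may have odd valuation at primes dividing $y$. It then cannot be used in this way, and we must rely on the dimension count of Section~2, which does not specify the inertia group at $p$. This is why our method leaves each part of the conjecture, taken separately, unproved.

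\end{document}
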